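# The factors of f(x) − g(y), and the Davenport–Lewis–Schinzel problem in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Behajaina, König and Neftin determined when $f(x)-g(y)$ is reducible in characteristic 0. We determine all of its irreducible factors over $\mathbb C$. We also extend their criterion to every field whose characteristic does not divide both degrees. Both results rest on a theorem about two permutation actions with a common transitive cyclic subgroup. The arguments need no computer calculation and do not use their theorem.

## 1. Results

### What was known

Let $T_n$ be the Chebyshev polynomial with $T_n(z+1/z)=z^n+z^{-n}$, and put $D_\alpha=x^4-4\alpha x^2+2\alpha^2$.

An *exceptional pair* is a pair of indecomposable $h,h^*\in\mathbb C[x]$, not differing by a linear substitution, with $h(x)-h^*(y)$ reducible. By work of Fried and Feit, such pairs have degree 7, 11, 13, 15, 21 or 31. They are written out in [CC].

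The best general result is due to Behajaina, König and Neftin [BKN]. In characteristic 0, $f(x)-g(y)$ is reducible exactly when $f$ and $g$ have nonlinear left composition factors which, up to linear changes, are equal, form an exceptional pair, or form the pair $(D_\alpha,-\frac14D_{2\alpha})$. Their proof uses Magma and the companion paper [BKN2]. König [Kö] has since completed the related Hilbert–Siegel problem over $\mathbb Q$.

The criterion does not identify the factors. For example, it says nothing about how $h(f_1(x))-h(g_1(y))$ splits beyond the divisor $f_1(x)-g_1(y)$. The factors were known for indecomposable $f,g$ [Fr70, CC], and factors of degree at most 2 were known for all $f,g$ [Bi, KMS]. In positive characteristic there were examples [Bl] and the classification of quadratic factors [KMS]; [BKN, §1.2] lists the general problem there as open.

### All factors over ℂ

Call $(P,Q,\Psi)$ *basic* if it appears in the list below. We allow rescaling $\Psi$, and replacing the triple by $(\mu\circ P\circ\lambda_1,\ \mu\circ Q\circ\lambda_2,\ \Psi(\lambda_1(x),\lambda_2(y)))$ with $\mu,\lambda_1,\lambda_2$ of degree 1.

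1. $P=Q=x$ and $\Psi=x-y$.
2. $P=T_n$, $Q=(-1)^jT_n$ and $\Psi=x^2-2xy\cos\frac{\pi j}n+y^2-4\sin^2\frac{\pi j}n$, where $0<j<n$.
3. $P=Q$ has 2-transitive monodromy group, and $\Psi=(P(x)-P(y))/(x-y)$.
4. $(P,Q)$ is an exceptional pair, and $\Psi$ is one of the two irreducible factors of $P(x)-Q(y)$.
5. $P=h(x^r+a)$ and $Q=h(y^r+b)$. Here $h$ has degree $q+1$ and two finite critical values $t_1,t_2$ as in the table, and $a,b$ are the two simple points over $t_1$. The quotient $(P(x)-Q(y))/(x^r-y^r+a-b)$ has $r$ irreducible factors of degree $q$, and $\Psi$ is one of them.
6. $P=h(x^2+a)$ and $Q=h^*(y^2+b)$. Here $(h,h^*)$ is an exceptional pair of degree 7 or 13 whose finite branch cycles have orders 2 and 3. Its group acts on the points and lines of the projective plane of order $q=2$ or $3$, and $a,b$ correspond to the centre and the axis of the branch cycle of order 2. After the substitution, the factor of degree $q^2$ of $h(u)-h^*(v)$ splits into two irreducible factors of degree $q^2$, and $\Psi$ is one of them.

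| $q$ | Mon$(h)$ | multiplicities over $t_1$ | over $t_2$ | $r$ | $\deg P$ |
|---|---|---|---|---|---|
| 3 | $S_4=\mathrm{PGL}_2(3)$ | $2,1,1$ | $3,1$ | 2 | 8 |
| 4 | $A_5=\mathrm{PGL}_2(4)$ | $3,1,1$ | $2,2,1$ | 3 | 15 |
| 5 | $\mathrm{PGL}_2(5)$ | $4,1,1$ | $2,2,1,1$ | 2 | 12 |
| 7 | $\mathrm{PGL}_2(7)$ | $2,2,2,1,1$ | $3,3,1,1$ | 2 | 16 |
| 7 | $\mathrm{PGL}_2(7)$ | $3,3,1,1$ | $2,2,2,1,1$ | 3 | 24 |
| 9 | $\mathrm{P\Gamma L}_2(9)$ | $4,4,1,1$ | $2,2,2,1,1,1,1$ | 2 | 20 |

**Theorem A.** *Let $f,g\in\mathbb C[x]$ be nonconstant, and let $\Phi$ be an irreducible factor of $f(x)-g(y)$. Then there are a basic triple $(P,Q,\Psi)$ and polynomials $w,f_1,g_1$ with*
$$f=w\circ P\circ f_1,\qquad g=w\circ Q\circ g_1,\qquad \Phi=\Psi(f_1(x),g_1(y)).$$
*All eight cases in (5) and (6) occur, and none can be omitted.*

Conversely, every such $\Psi(f_1(x),g_1(y))$ divides $f(x)-g(y)$. So the irreducible factors are exactly the members of this finite list that are minimal under divisibility.

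Decomposable pairs like those in (5) and (6) arise in Müller's work on Kronecker conjugacy [Mü98]; compare also the exceptional compositions in [BKN2]. The new assertion is that the list is complete.

For example, Theorem A gives the cubic analogue of Bilu's theorem. An irreducible cubic factor is $f_1(x)-g_1(y)$, or has type (3) with $\deg P=4$, type (4) with $\deg P=7$, or type (5) with $q=3$. The last case is explicit: for $s^2=-2$ and $h=u^4+8u^3+18u^2$,
$$h(x^2-4+s)-h(-y^2-4-s)=(x^2+y^2+2s)\,\Psi(x,y)\,\Psi(x,-y),$$
$$\Psi=(x-y)(x^2-sxy-y^2)+(s-4)x+(s+4)y .$$

### Arbitrary fields

**Theorem B.** *Let $k$ be any field and let $f,g\in k[x]$ be nonconstant. Assume that $\operatorname{char}k$ does not divide both $\deg f$ and $\deg g$. Then $f(x)-g(y)$ is reducible over $k$ if and only if $f=P\circ f_1$ and $g=Q\circ g_1$ over $k$, where $\deg P=\deg Q>1$ and one of the following holds.*

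1. *$P=Q$.*
2. *$\operatorname{char}k\ne2$, $P=\mu\circ D_\alpha$ and $Q=\mu\circ(-\frac14D_{2\alpha})$, with $\alpha\in k$ and $\deg\mu=1$.*
3. *$P(x)-t$ and $Q(y)-t$ have the same splitting field over $k(t)$. Its group acts on the two sets of roots as $\mathrm{PSL}_2(11)$ in its two actions of degree 11, or as a group between $\mathrm{PGL}_s(q)$ and $\mathrm{P\Gamma L}_s(q)$, $s\ge3$, on points and hyperplanes.*

In characteristic 0, case 3 gives the exceptional pairs, and we recover the main theorem of [BKN]. In characteristic $p$, case 3 occurs in infinitely many degrees [Bl]. Wild ramification at finite points is allowed. We do not treat the case where $p$ divides both degrees.

**Theorem C.** *Let a finite group $G$ act on sets $X$ and $Y$, and suppose that some cyclic subgroup is transitive on both. Then $G$ is intransitive on $X\times Y$ if and only if there are quotient $G$-sets $\bar X,\bar Y$, of the same size $d>1$ and with the same kernel, such that one of the following holds.*

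1. *They are isomorphic and primitive.*
2. *$d=4$, and they are the vertices and the edges of a square under its full symmetry group.*
3. *They are 2-transitive and nonisomorphic, with the same permutation character.*

The proof of Theorem C does not use the classification of finite simple groups. There is no genus hypothesis, so it applies to any two covers of a curve that are totally and tamely ramified over a common point. It also applies to two number fields with a common inert prime.

**Sources of ideas.** Passing to a common Galois closure is due to Fried [Fr73]. That reducibility forces a diagonal block kernel is a central idea of [BKN]. Lemma 3 below is a bipartite relative of the Kovács–Li structure theory of arc-transitive circulants. Lemma 2 uses the argument of Ma's lemma, and §4 adapts a product argument for relative difference sets; see [Po] for both.

## 2. Notation and quoted results

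Throughout, $C=\langle c\rangle\le G$ is transitive on the $G$-sets considered.

Let $|X|=n$. A block system with $d$ blocks consists of the orbits of $\langle c^d\rangle$. So $X$ has at most one quotient $X_d$ of size $d$. The set $D(X)$ of sizes that occur is closed under gcd and lcm. A *minimal block* is one that is minimal among blocks with more than one point.

Let $V_d\subseteq\mathbb Q[X]$ be the space of functions pulled back from $X_d$. Let $U_d(X)$ be the orthogonal complement in $V_d$ of the sum of the $V_{d'}$ with $d'\in D(X)$ a proper divisor of $d$.

**(F1)** (Pakovich–Muzychuk [PM, §3].) The $U_d(X)$ are irreducible $\mathbb QG$-modules, and $\mathbb Q[X]$ is their orthogonal direct sum.

The eigenvalues of $c$ on $U_d(X)$ are the $d$-th roots of unity that are not $d'$-th roots of unity for any such $d'$. This gives:

> **(2.1)** If $U_d(X)\cong U_{d_1}(Y)$, then $d=d_1$, and $d$ covers the same elements in the lattices $D(X)$ and $D(Y)$.

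**(F2)** (Burnside, Schur.) A primitive group containing a full cycle is 2-transitive or is a subgroup of $\mathrm{AGL}_1(p)$ of prime degree $p$. In the latter case its subgroups of index $p$ are conjugate.

**(F3)** ([Fe, Jo].) A 2-transitive group containing a full cycle is alternating, symmetric, $\mathrm{PSL}_2(11)$, $M_{11}$ or $M_{23}$ (in degree 11, 11, 23), or lies between $\mathrm{PGL}_s(q)$ and $\mathrm{P\Gamma L}_s(q)$. The only pairs of nonisomorphic such actions with the same character are those in Theorem B(3).

**(F4)** (Müller [Mü95].) The monodromy group of an indecomposable complex polynomial is cyclic, dihedral, symmetric, alternating of odd degree, or in the following list. The brackets give the possible orders of the finite branch cycles, and all cases occur.

- $\mathrm{PSL}_3(2)$: (2,3), (2,4), (2,2,2).
- $\mathrm{PSL}_3(3)$: (2,3), (2,4), (2,6), (2,2,2).
- $\mathrm{PSL}_4(2)$: (2,4), (2,6), (2,2,2).
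- $\mathrm{PSL}_2(11)$ and $\mathrm{PGL}_2(7)$: (2,3).
- $\mathrm{P\Gamma L}_2(8)$: (2,3), (3,3).
- $\mathrm{PGL}_2(5)$, $\mathrm{P\Gamma L}_2(9)$, $\mathrm{P\Gamma L}_3(4)$, $\mathrm{PSL}_5(2)$, $M_{11}$ and $M_{23}$: (2,4).

**(F5)** (Ritt; see [ZM, Theorem 2.17 and Lemma 3.3].) A complex polynomial with cyclic or dihedral monodromy is, up to linear changes, $x^n$ or $T_n$ respectively. Suppose that $P$ has left factors of coprime degrees $m,e>1$ with $me=\deg P$. Then one of these factors has cyclic monodromy, or $P$ has dihedral monodromy.

We also use the standard dictionary. Let $X,Y$ be the sets of roots of the separable polynomials $f(x)-t$ and $g(y)-t$, and let $G$ be the Galois group of their product over $k(t)$. Irreducible factors of $f(x)-g(y)$ correspond to $G$-orbits on $X\times Y$. By Lüroth's theorem and total ramification at infinity, quotients of $X$ correspond to polynomial left factors of $f$.

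## 3. Reduced orbits

View a $G$-orbit $R\subseteq X\times Y$ as a bipartite graph. Call it *thin* if distinct points have distinct neighbourhoods, and *reduced* if it is thin and connected.

The connected components of $R$ form a common quotient of $X$ and $Y$. Identifying points with equal neighbourhoods gives the *thin quotient* of $R$, and $R$ is its full preimage. Two blocks are *adjacent* if $R$ meets their product. The group $G$ is transitive on the adjacent pairs from two given block systems.

**Lemma 1.** *If $R$ is thin, then $X$ and $Y$ have the same kernel, the same size $n$, and the same sizes of minimal blocks.*

*Proof.* An element acting trivially on one side preserves all neighbourhoods of points on the other side, so it acts trivially there too. Both sizes therefore equal the order of $c$ modulo the common kernel.

Let $A:\mathbb Q[X]\to\mathbb Q[Y]$ be the incidence operator, and let $E=\{d:AU_d(X)\ne0\}$. The indicator functions of neighbourhoods in $X$ are orthogonal to $\ker A$, so they lie in $V_{\operatorname{lcm}E}$. They separate points, so $\operatorname{lcm}E=n$.

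Let $m$ be maximal under divisibility in $D(X)\setminus\{n\}$, and let $d\in E$. Since $D(X)$ is distributive, $\gcd(d,m)$ equals $d$ or is covered by $d$. By (F1) and (2.1), it lies in $D(Y)$. Hence
$$m=\operatorname{lcm}_{d\in E}\gcd(d,m)\in D(Y).$$
By symmetry, $D(X)\setminus\{n\}$ and $D(Y)\setminus\{n\}$ have the same maximal elements. ∎

**Lemma 2.** *Let $M$ act faithfully and 2-transitively on sets $B,B'$ of size $e\ge3$, with the same character.*

*(a) $M$ has two orbits on $B\times B'$, and they have different sizes.*

*(b) Suppose that $B'$ is $B$ twisted by an automorphism $\alpha$ of $M$ which fixes an $e$-cycle $z\in M$. Then $B\cong B'$.*

*Proof.* The common character has norm 2, so there are two orbits. Let $T$ be the incidence matrix of one of them, of valency $\kappa$. By 2-transitivity, $T^{\mathsf t}T=\nu I+\lambda J$, where $\nu,\lambda$ are integers and $J$ is the all-ones matrix. Thus
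$$\kappa=\nu+\lambda,\qquad \kappa^2=\nu+\lambda e,\qquad (e-1)\nu=\kappa(e-\kappa).$$
If $e=2\kappa$, then $2\kappa-1$ divides $\kappa^2$, so $e=2$. This proves (a).

For (b), if $\nu=1$ then $\kappa\in\{1,e-1\}$, and one orbit is the graph of an isomorphism. So suppose that a prime $\ell$ divides $\nu$.

We have $Tg=\alpha(g)T$ for $g\in M$. In particular $T$ commutes with $z$. Hence $T=\delta(z)$, where $\delta(t)$ has degree less than $e$ and its $e$ coefficients are 0 or 1 and not all equal.

Let $N$ be the order of $\alpha$. Then $T^N$ commutes with $M$, so it is scalar on the functions of sum zero. On that space $T/\sqrt\nu$ is orthogonal. Therefore
$$\delta(\zeta)^{2N}=\nu^N\qquad\text{whenever }\zeta^e=1,\ \zeta\neq1. \tag{3.1}$$

If $\ell\nmid e$, then $1+t+\dots+t^{e-1}$ is squarefree modulo $\ell$. By (3.1) it divides $\delta$ modulo $\ell$, which is impossible.

If $\ell\mid e$, the relations above give in turn $\ell\mid\kappa$, $\ell\mid\lambda$ and $\ell^2\mid\nu$. Write $e=\ell^je'$ with $\ell\nmid e'$. The ring
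$$\mathcal O=\mathbb Z_\ell[t]\Big/\Big(\frac{t^e-1}{t^{e/\ell}-1}\Big)\cong\mathbb Z_\ell[\zeta_{\ell^j}][\mathbb Z/e']$$
is a product of discrete valuation rings. By (3.1), $\delta/\ell$ is integral over it, so $\delta\in\ell\mathcal O$.

Hence $(t^{e/\ell}-1)\delta$, reduced modulo $t^e-1$, is divisible by $\ell$. Its coefficients are $0,\pm1$, so it is zero. Then $\delta$ vanishes at primitive $e$-th roots of unity, contradicting (3.1). ∎

**Lemma 3.** *Let $R$ be reduced, $G$ faithful and $n>1$. Let $e$ be the size of a minimal block, put $m=n/e$, and let $M$ be the subgroup acting trivially on both $X_m$ and $Y_m$. Then $M$ is faithful and primitive on every block of size $e$ in $X$ and $Y$, always with the same character. Moreover, one of the following holds.*

*(a) $e$ is prime and $M=\langle c^m\rangle$.*

*(b) $M$ is not regular on the blocks, $\gcd(m,e)=1$, $X\cong X_m\times X_e$ and $Y\cong Y_m\times Y_e$.*

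*Proof.* The element $z=c^m\in M$ is a full cycle on each block $B$. So the $M$-invariant block systems of $B$ are determined by their sizes, and are therefore $G_B$-invariant. Since $G_B$ is primitive on $B$, so is $M$. By Lemma 1, the same holds in $Y$.

Let $B,B'$ be adjacent. If $R$ contained $B\times B'$, the same would hold for all adjacent pairs, contrary to thinness. So $M$ is intransitive on $B\times B'$. By (F1), each of $\mathbb Q[B]$ and $\mathbb Q[B']$ is the sum of the trivial module and one irreducible $M$-module. They are therefore isomorphic.

By connectedness, all the blocks have isomorphic modules. In particular $M$ has the same kernel on all of them, and this kernel is trivial.

If $M$ is regular on $B$, we have (a). Otherwise distinct points of $B$ have distinct stabilizers in $M$. The $M$-set $cB$ is $B$ twisted by conjugation by $c$, which fixes $z$. By (F2) and Lemma 2(b), $cB\cong B$. So all blocks in $X$ are isomorphic $M$-sets.

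The $G$-map $\xi\mapsto M_\xi$ thus has an image of size $e$, and it is bijective on each block. Hence $X\cong X_m\times X_e$, and transitivity of $C$ gives $\gcd(m,e)=1$. The same argument applies to $Y$. ∎

## 4. Proofs of Theorems C and B

### Proof of Theorem C

In each of the three cases $G$ is intransitive on $\bar X\times\bar Y$, hence on $X\times Y$.

For the converse, replace $X,Y$ by quotients such that $G$ is intransitive on $X\times Y$ and $|X||Y|$ is minimal. Let $R$ be an orbit. By minimality it is thin. By Lemma 1, we may assume that $G$ is faithful on both sets and that $|X|=|Y|=n>1$.

If $R$ is disconnected, then $X$ and $Y$ have a nontrivial common quotient, and minimality gives case 1. If $X$ is primitive, then so is $Y$, and (F1) shows that their characters agree. Then (F2) gives case 1 or 3. So assume that $R$ is connected and $X$ is imprimitive.

**Step 1: there is only one size of minimal block.** Two different sizes would be coprime, because intersections of blocks are blocks. Take minimal blocks $B\subset X$ and $B'\subset Y$ of coprime sizes.

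By minimality, $G_{B'}$ is transitive on $X$ and $G_B$ is transitive on $Y$. So $G_B\cap G_{B'}$ is transitive on $B$ and on $B'$, hence on $B\times B'$. Since $G$ is transitive on such pairs of blocks, it is transitive on $X\times Y$, a contradiction.

Call this size $e$, and put $m=n/e>1$. Every element of $D(X)\setminus\{n\}$ divides $m$, which excludes Lemma 3(b). So $e=p$ is prime, and $M=\langle z\rangle$ is normal in $G$, where $z=c^m$.

The group $G$ is transitive on $X_m\times Y_m$ but not on $X\times Y$. By (F1) and (2.1),
$$U_n(X)\cong U_n(Y). \tag{4.1}$$
Here $U_n=V_m^\perp$ consists of the functions with sum zero on each block.

**Step 2: two quotients of size $p$.** For blocks $B\subset X$ and $B'\subset Y$, the group $G_B\cap G_{B'}$ permutes the $p$ orbits of $M$ on $B\times B'$ as an intransitive subgroup of $\mathrm{AGL}_1(p)$. It therefore fixes one of them. So some $G$-orbit $R_1$ meets every $B\times B'$ in the graph of a bijection.

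Let $\Sigma_X$ be the set of transversals $(\xi_B)_B$ to the blocks of $X$, where $(\xi_B)$ is identified with $(z^{a_B}\xi_B)$ whenever $\sum a_B\equiv0\pmod p$. This is a $G$-set of size $p$.

The centralizer $G_0$ of $z$ acts on $\Sigma_X$ by translations, through a homomorphism $\tau_X:G_0\to\mathbb Z/p$. Explicitly, $\tau_X(g)=\sum a_B$ if $g\xi_B=z^{a_B}\xi_{gB}$. The transversal $\xi,c\xi,\dots,c^{m-1}\xi$ shows that $\tau_X(c)=1$, so $\Sigma_X$ is transitive. Define $\Sigma_Y$ and $\tau_Y$ in the same way.

The $R_1$-neighbourhood of a point is a transversal on the other side. Hence **$\Sigma_Y$ is a quotient of $X$, and $\Sigma_X$ is a quotient of $Y$.**

**Step 3: $p=2$.** Let $\omega=\exp(2\pi i/p)$. On the $\omega$-eigenspace of $z$ in $\mathbb C[X]$, an element $g\in G_0$ acts by a monomial matrix of determinant $\pm\omega^{\tau_X(g)}$.

If $p$ is odd, (4.1) therefore gives $\tau_X=\tau_Y$. The $G_0$-orbits on $\Sigma_Y\times\Sigma_X$ then have size $p$. Since $[G:G_0]<p$, the group $G$ is intransitive on this product. This contradicts minimality, since $p<n$.

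**Step 4: $m=2$.** As $p=2$, the only orbits on $X\times Y$ are $R_1$ and its complement. So (4.1) gives $\operatorname{End}_G(U_n)=\mathbb Q$.

Fix $\xi\in X$ and $\eta\in Y$. Put $\varepsilon_j=1$ if $(\xi,c^j\eta)\in R_1$, and $\varepsilon_j=-1$ otherwise. Then $\varepsilon_{j+m}=-\varepsilon_j$.

The matrix $H=(\varepsilon_{j-i})_{0\le i,j<m}$ represents a $G$-homomorphism between the two modules $U_n$, in the bases $c^i\xi-c^{i+m}\xi$ and $c^j\eta-c^{j+m}\eta$. So $HH^{\mathsf t}$ is scalar, and $H$ is a Hadamard matrix.

Its first two rows differ in $m/2$ places. This is the number of sign changes in $\varepsilon_{-1},\varepsilon_0,\dots,\varepsilon_{m-1}$, which is odd because $\varepsilon_{m-1}=-\varepsilon_{-1}$. A Hadamard matrix of order greater than 2 has order divisible by 4. Hence $m=2$.

So $G$ is an imprimitive subgroup of $S_4$ containing a 4-cycle. By minimality $X\not\cong Y$. Thus $G$ is dihedral of order 8, in its two faithful transitive actions of degree 4. This is case 2. ∎

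### Proof of Theorem B

Cases 1 and 3 clearly give reducibility. So does case 2, because
$$D_\alpha(x)+\tfrac14D_{2\alpha}(y)=(x^2-xy+\tfrac12y^2-2\alpha)(x^2+xy+\tfrac12y^2-2\alpha).$$

Conversely, suppose that $f(x)-g(y)$ is reducible. The list is symmetric up to linear changes, so we may assume that $\operatorname{char}k\nmid n=\deg f$. A purely inseparable extension does not affect the irreducibility of the separable polynomial $f(x)-t$. So we may remove a right factor $y^{p^j}$ from $g$ and assume that $g'\ne0$.

Take $G,X,Y$ as in §2, and let $N$ be the kernel of $G$ on $X$. The orbits on $X\times Y$ correspond to those on $X\times(Y/N)$.

Let $I\le G$ be the image of the absolute Galois group of $\bar k((1/t))$. Both $f(x)-t$ and $g(y)-t$ are irreducible over this field, by their Newton polygons. So $I$ is transitive on $X$ and on $Y$. Also $f(x)-t$ splits over the cyclic extension $\bar k((t^{-1/n}))$, so the image of $I$ in $G/N$ is cyclic.

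Apply Theorem C to $G/N$ acting on $X$ and $Y/N$. It gives left factors $P,Q$ of a common degree dividing $n$. Its case 1 gives $P=Q$ after a linear substitution. Its case 3 gives our case 3, by (F3).

In case 2 the characteristic is not 2, and $P$ is a composite of two quadratics. After linear changes, $P=D_\alpha$. Let $\pm x_1,\pm x_2$ be the roots of $D_\alpha(x)-t$. The element $y=x_1+x_2$ generates the fixed field of the stabilizer of an edge of the square. From $x_1^2+x_2^2=4\alpha$ and $x_1^2x_2^2=2\alpha^2-t$ we get $t=-\frac14D_{2\alpha}(y)$. So $Q=-\frac14D_{2\alpha}$ after a linear substitution. ∎

## 5. Theorem A: reduction to central extensions

From now on the field is $\mathbb C$, and $C$ is an inertia group at infinity.

Let $R$ be the orbit corresponding to $\Phi$. Its components give a common left factor $w$ of $f$ and $g$. Removing $w$ replaces $R$ by one of its components. Passing to the thin quotient then gives
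$$f=w\circ P\circ f_1,\qquad g=w\circ Q\circ g_1,\qquad\Phi=\Psi(f_1(x),g_1(y)),$$
where $\Psi$ is an irreducible factor of $P(x)-Q(y)$ whose orbit is reduced.

It remains to show that such a triple is basic. So let $R$ be reduced. By Lemma 1, $G=\operatorname{Mon}(P)=\operatorname{Mon}(Q)$ and $\deg P=\deg Q=n$.

**Lemma 4.** *If a subgroup $N\le C$ is normal in $G$ but not central, then $G$ is dihedral of order $2n$.*

*Proof.* The orbits of $N$ give a decomposition $P=h\circ v$ with $\deg v=e=|N|$. Expand the roots of $v(x)=s$ at infinity as
$$x_j=\sum_{i\le1}a_i\zeta^{ij}s^{i/e}\qquad(j\in\mathbb Z/e),$$
where $\zeta$ is a primitive $e$-th root of unity and $a_1\ne0$.

The group $\operatorname{Mon}(v)$ acts by maps $j\mapsto\lambda j+\beta$, with $\lambda$ ranging over a subgroup $\Lambda\le(\mathbb Z/e)^\times$. Since $G=CG_B$ for a block $B$, the group $\Lambda$ is the image of $G$ in $\operatorname{Aut}N$. In particular $\Lambda\ne1$.

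The resolvents $L_l=\sum_j\zeta^{-lj}x_j$ with $l\in\Lambda$ are permuted transitively by $\operatorname{Mon}(v)$, up to $e$-th roots of unity, and $L_1\ne0$. So $\prod_{l\in\Lambda}L_l^e$ is a nonzero polynomial in $s$. With representatives $1\le l<e$, the expansions show that its degree is at most
$$1-\sum_{l\in\Lambda,\ l\ne1}(e-l).$$
Hence $\Lambda=\{\pm1\}$, $e\geq 3$, and $v$ is $T_e$ up to linear changes.

The character $G\to\Lambda$ is trivial on $C$, so it ramifies over at least two finite points $t_1,t_2$. Its pullback along $h$ ramifies only at the two finite critical values of $v$. So all other points of $h^{-1}\{t_1,t_2\}$ have even multiplicity. Therefore $P^{-1}\{t_1,t_2\}$ has at most two points of odd multiplicity, and at most $n+1$ points in all.

By Riemann–Hurwitz it has at least $n+1$ points. Equality forces all these multiplicities to be at most 2, and leaves no other finite critical value. So $G$ is generated by two involutions whose product generates $C$. ∎

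If $G=C$, then $R$ is a matching, so $n=1$ and we have type (1).

If $G$ is dihedral, then $P$ and $Q$ are Chebyshev polynomials with the same critical values. We may take $P=T_n$ and $Q=\pm T_n$. The components of $P(x)=Q(y)$ are parametrized by $x=z+1/z$, $y=\zeta z+1/(\zeta z)$ with $\zeta^n=\pm1$. The nonlinear ones have type (2).

By Lemma 4, we may now assume:

> **(N)** $C$ is not normal in $G$, and every normal subgroup of $G$ contained in $C$ is central.

If $P$ is indecomposable, then so is $Q$, by Lemma 1. Both actions are 2-transitive by (F2), and we have type (3) or (4).

**Proposition 5.** *Assume (N), and let $P$ be decomposable. Then every minimal block system of $X$ consists of the orbits of a central subgroup $M\le C$ of prime order. The image of $R$ in $X/M\times Y/M$ is reduced, and $G/M$ is faithful on both sides.*

*Proof.* Use the notation of Lemma 3. Here $m>1$.

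**Case (b) of Lemma 3 is impossible.** If $M\le\mathrm{AGL}_1(e)$, then $\langle c^m\rangle$ is normal in $G$ and not central, contrary to (N). So $M$ is 2-transitive on the blocks. By Lemma 2(a), $G$ preserves each $M$-orbit on $X_e\times Y_e$.

Since $M$ is trivial on $X_m\times Y_m$, the orbit $R$ is the product of its images $R_m$ and $R_e$. Hence $R_m$ is reduced. The action on $X_m$ is then not cyclic, since otherwise $R_m$ would be a matching. The action on $X_e$ is not cyclic either. By (F5), $G$ is dihedral, contrary to (N).

So $M=\langle c^m\rangle$ has prime order $p$ and is central. For adjacent blocks $B,B'$, the group $G_B\cap G_{B'}$ permutes the $p$ orbits of $M$ on $B\times B'$ by translations. By thinness it is intransitive on them. So $R\cap(B\times B')$ is a single $M$-orbit.

**The image $R'$ of $R$ in $X_m\times Y_m$ is thin.** Using $c$, write $R'=\{(i,j):j-i\in\Delta\}$ with $\Delta\subseteq\mathbb Z/m$. Let $\beta$ be the order of the group of translations preserving $\Delta$, and put $l=m/\beta$. The thin quotient of $R'$ lies in $X_l\times Y_l$. We must show that $\beta=1$.

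Let $F\subseteq X$ and $F'\subseteq Y$ be adjacent fibres over $X_l$ and $Y_l$. They have size $p\beta$. Their common stabilizer $S$ contains $c^l$, which is a full cycle on both. The group $S$ is transitive on $F/M\times F'/M$, while its orbit $R\cap(F\times F')$ has density $1/p$ in $F\times F'$.

Theorem C, applied to $S$, gives quotients $\bar F,\bar F'$ of size $d$. Transitivity on $F/M\times F'/M$ shows that $d\nmid\beta$. So the central subgroup $M$ acts nontrivially on them. There are two possibilities.

- They are primitive. Then $d=p$, and $S$ acts on both through the same group of order $p$.
- They are the vertices and edges of a square. Then $d=4$ and $p=2$.

In both cases every orbit on $\bar F\times\bar F'$ has density $1/p$. So $R\cap(F\times F')$ is the full preimage of its image. This holds for all adjacent pairs of fibres. Thus $\xi$ and $c^{ld}\xi$ always have the same neighbourhood, and thinness gives $d=p\beta$.

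If $\beta>1$, then $S$ acts on $F$ and $F'$ themselves as the dihedral group of order 8, with equal kernels. Let $K$ be the kernel of $G$ on $X_l$, which by Lemma 1 is also its kernel on $Y_l$. It has the same kernel on any two adjacent fibres. By connectedness, it is faithful on $F$.

So $\langle c^l\rangle$ is the unique cyclic subgroup of order 4 in $K$, and is normal in $G$. It is not centralized by $S$, contrary to (N). Hence $\beta=1$.

Finally, $R'$ is connected. By Lemma 1 the kernels on $X_m$ and $Y_m$ agree, so both equal $M$. ∎

Let $P$ be decomposable. The subgroup $C/M$ is not normal in $G/M$, so by Lemma 4 the quotient again satisfies (N). Iterating Proposition 5 gives a normal subgroup $Z\le C$, of order $r>1$, such that $X/Z$ and $Y/Z$ are primitive.

By (N), $Z$ is central. The group $\Gamma=G/Z$ is faithful and 2-transitive on both quotients, of degree $m=n/r\ge4$. The image $R'$ of $R$ is reduced. After linear substitutions,
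$$P=h(x^r+a),\qquad Q=h^*(y^r+b),$$
where either $(h,h^*)$ is an exceptional pair or $h=h^*$.

We need one more consequence, which holds equally for $Y$.

> **(∗)** If $Z_0$ has prime index $p$ in $Z$, then $X/Z_0$ has no quotient of size $p$ on which $Z$ is transitive.

Indeed, applying Proposition 5 along a composition series of $Z_0$ shows that $R$ remains reduced modulo $Z_0$. The centre of $G/Z_0$ is $Z/Z_0$, because $\Gamma$ has trivial centre. So, by Proposition 5 again, the only minimal blocks of $X/Z_0$ are the $Z$-orbits. A fibre of a quotient as in (∗) would contain a different minimal block.

## 6. Theorem A: the eight remaining cases

For a $Z$-orbit $B\subset X$, define $\psi_B:G_B\to Z$ by $g\xi=\psi_B(g)\xi$ for $\xi\in B$. Define $\psi'_{B'}$ likewise for $B'\subset Y$. Both are the identity on $Z$. By (∗), neither extends to a homomorphism on $G$, even modulo a subgroup of prime index in $Z$.

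For adjacent $B,B'$ we have
$$\psi_B=\psi'_{B'}\quad\text{on }G_B\cap G_{B'}. \tag{6.1}$$
Otherwise $R$ would be invariant under a nontrivial element of $Z$ acting on $Y$ alone, contrary to thinness.

A cycle of length $e$ through $B$ of a branch cycle $\sigma\in G$ corresponds to a point of multiplicity $e$ of $h$. The local monodromy of $x^r+a$ over that point is $\psi_B(\sigma^e)$. So, among finite points, $\psi$ is totally ramified at $a$ and unramified elsewhere. The same holds for $\psi'$ and $b$.

Let $H=G_B/Z$, a point stabilizer in $\Gamma$.

### 6.1. The pair $(h,h^*)$ is exceptional

Let $\sigma$ be the branch cycle over $h(a)$, and let $o$ be its order in $\Gamma$. Since $h$ does not have cyclic monodromy, the fibre contains a point other than $a$. There $\psi$ is unramified, so the element $\sigma^o\in Z$ is trivial. Total ramification at $a$ then gives $r\mid o$.

By (F4), $\gcd(r,m)=1$ unless $\Gamma=\mathrm{PSL}_4(2)\cong A_8$ and $3\mid r$. In that case take $Z_0$ of index 3 in $Z$. The Schur multiplier of $A_8$ has order 2, so $G/Z_0\cong C_3\times A_8$. But this group has no element of order $45=|C/Z_0|$. Hence $\gcd(r,m)=1$.

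The transfer of $\psi_B$ is a homomorphism $G\to Z$ which is the $m$-th power map on $Z$. A suitable power $\chi$ of it is the identity on $Z$. Thus $G=Z\times\Gamma$, and $\psi=\chi\theta$ and $\psi'=\chi\theta'$ for characters $\theta,\theta'$ of the point stabilizers in $\Gamma$. By (∗), $\theta$ and $\theta'$ map onto $Z$ and do not extend to $\Gamma$.

For $\mathrm{PSL}_2(11)$, $\mathrm{PSL}_4(2)$ and $\mathrm{PSL}_5(2)$, the group $H$ is perfect. For $\mathrm{P\Gamma L}_3(4)$, the only nontrivial linear character of $H$ records the field automorphism, and it extends to $\Gamma$.

This leaves $\Gamma=\mathrm{PSL}_3(q)$ with $q=2,3$. Here $H$ is $S_4$ or $\mathrm{AGL}_2(3)$, with abelianization of order 2. So $r=2$. For a point $\xi$ of the plane, $\theta_\xi$ is the sign of the action on the lines through $\xi$. For a line $\ell$, $\theta'_\ell$ is the sign of the action on the points of $\ell$.

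An involution $\tau\in\Gamma$ is a central collineation. At its centre, $\theta(\tau)=1$. It has at least two other fixed points. At each of them it swaps exactly two lines, so $\theta(\tau)=-1$ there. The dual statements hold for $\theta'$.

Thus, for either lift of $\tau$ to $G$, the character $\psi$ is nontrivial at some fixed point. Taking powers, we see that $\psi$ ramifies over every finite branch point of $h$ of even order. So there is only one such branch point, and by (F4) the orders are (2,3).

The lift of the involution must be $(-1,\tau)$, since $(1,\tau)$ gives at least two ramified points. So $a$ is its centre and $b$ is its axis. Finally, (6.1) fails for the incident pair formed by the centre and a line through it other than the axis. So $R'$ is non-incidence, of valency $q^2$. This is type (6).

**Existence.** Take $G=\{\pm1\}\times\Gamma$ acting on the cosets of $\ker(\chi\theta)$ and of $\ker(\chi\theta')$. Lift the branch cycles $\tau,\rho$ of orders 2 and 3 to $(-1,\tau)$ and $(1,\rho)$. These generate $G$.

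Each of the two resulting double covers has just one finite branch point, namely $a$ or $b$. So they are $x^2+a$ and $y^2+b$. If $\xi\notin\ell$, intersection with $\ell$ identifies the lines through $\xi$ with the points of $\ell$. Thus (6.1) holds for non-incident pairs. The preimage of non-incidence therefore splits into two orbits of valency $q^2$.

### 6.2. The case $h=h^*$

Identify $X/Z$ with $Y/Z$. Since $R'$ is connected, it is the complement of the diagonal.

**We have $a\ne b$.** Suppose that $a=b$, so that $\psi=\psi'$. Factoring out a subgroup of prime index in $Z$, we may assume that $r=p$ is prime.

Let $\sigma$ be the branch cycle over $h(a)$. Let $e$ be the multiplicity of $a$, and $e'$ that of any other point in the fibre. Applying (6.1) to $\sigma^{\operatorname{lcm}(e,e')}$ shows that $p$ divides $\operatorname{lcm}(e,e')/e$. So $e'$ is divisible by a higher power of $p$ than $e$ is. Hence
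$$h(u)-h(a)=\big((u-a)^sA(u)^p\big)^{p^j},\qquad p\nmid s,$$
for a nonconstant polynomial $A$. Indecomposability gives $j=0$. But then
$$P(x)-h(a)=\big(x^sA(x^p+a)\big)^p,$$
which gives a quotient forbidden by (∗).

So $\theta=\psi/\psi'$ is a character of $H$ of order $r$ whose only finite ramification points are $a$ and $b$.

If $g$ fixes three distinct points $B_1,B_2,B_3$ of $X/Z$, then (6.1) gives
$$\psi_{B_1}(g)=\psi'_{B_2}(g)=\psi_{B_3}(g)=\psi'_{B_1}(g).$$
Thus **$\theta$ kills every element of $H$ with at least three fixed points.** This excludes the following groups in (F4).

- For $A_m$ with $m\ge7$, $\mathrm{PSL}_2(11)$, $M_{23}$, $\mathrm{PSL}_4(2)$ and $\mathrm{PSL}_5(2)$, the group $H$ is perfect.
- For $S_m$ with $m\ge5$, the group $H$ is generated by transpositions.
- For $M_{11}$, the three-point stabilizer $Q_8$ is not contained in $[H,H]=A_6$, which has index 2 in $H$.
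- For $\mathrm{PSL}_3(2)$ and $\mathrm{PSL}_3(3)$, the nontrivial character of $H$ is $-1$ on an involution, by §6.1.
- For $\mathrm{P\Gamma L}_3(4)$ and $\mathrm{P\Gamma L}_2(8)$, the abelianization of $H$ is generated by a field automorphism, which fixes 7 or 3 points respectively.

There remain $\mathrm{PGL}_2(q)$ for $q=3,4,5,7$, and $\mathrm{P\Gamma L}_2(9)$. Here $H$ consists of maps $\xi\mapsto\gamma\xi^\phi+\beta$, with $\phi$ trivial unless $q=9$. The character $\theta$ kills translations and field automorphisms. So it records $\gamma$ modulo $r$-th powers, where $r\mid q-1$, and $r=2$ if $q=9$.

We now use that $\theta$ ramifies at exactly two finite points. By Riemann–Hurwitz, the indices of the finite branch cycles sum to $q$, where the index of a permutation is its degree minus its number of cycles.

- **$q=3$.** The character ramifies exactly at the fixed points of transpositions. So there is one transposition, and the other branch cycle must be a 3-cycle in order to generate $S_4$.
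- **$q=4$.** It ramifies exactly at the fixed points of 3-cycles. So there is one 3-cycle and one involution.
- **$q=5$.** The branch cycles are conjugate to $\xi\mapsto2\xi$ and $\xi\mapsto-\xi$. The value $r=4$ gives four ramification points, so $r=2$.
- **$q=7$.** They are conjugate to $\xi\mapsto-\xi$ and $\xi\mapsto2\xi$. The value $r=6$ gives four ramification points. The value $r=2$ gives the fixed points of the first, and $r=3$ those of the second.
- **$q=9$.** Involutions have index at least 3, and elements of order 4 have index at least 6. Equality holds in both, and the two branch cycles generate $\mathrm{P\Gamma L}_2(9)$. So they are conjugate to $\xi\mapsto\xi^3$ and to $\xi\mapsto\gamma\xi^3$ with $\gamma$ a nonsquare. The character ramifies at the two fixed points of the latter.

These are the six rows of type (5).

**Existence.** The polynomials $h$ exist by (F4), and for $q=3,4$ one may take $u^3(u-1)$ and $u^3(u^2+5u+40)$.

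Let $E=(\mathbb F_q^\times)^r$, viewed as a group of scalars. Put $G=\mathrm{GL}_2(q)/E$, or $\mathrm{\Gamma L}_2(9)/E$ if $q=9$. Let $X$ and $Y$ be the nonzero vectors and covectors modulo $E$. The group $Z=\mathbb F_q^\times/E$ is central. Both $X/Z$ and $Y/Z$ are the projective line, a covector corresponding to its kernel.

The preimage of the off-diagonal in $X\times Y$ consists of $r$ orbits of valency $q$. They are indexed by the value of the pairing in $\mathbb F_q^\times/E$.

Lift a branch cycle $\xi\mapsto\gamma\xi^\phi$ to $(v_1,v_2)\mapsto(v_1^\phi,\gamma v_2^\phi)$, and a unipotent branch cycle to a unipotent matrix. These lifts preserve orders. Every nontrivial cycle on the projective line has length equal to that order, so only fixed points can ramify.

Over $t_2$ the lift is unipotent or has $\gamma\in E$, and nothing ramifies. Over $t_1$ we have $\gamma\notin E$. There $X\to X/Z$ ramifies at one of the two fixed points, and $Y\to Y/Z$ at the other.

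So the two cyclic covers are $x^r+a$ and $y^r+b$. Their inertia at infinity contains $Z$, so the lifts generate $G$. The $r$ orbits give the stated factors.

### 6.3. None of the eight cases can be omitted

In both constructions $R'$ is reduced, and $R$ matches adjacent $Z$-orbits bijectively. So $R$ is thin.

The group $Z$, of prime order $r$, is transitive on the components of $R$. If $R$ were disconnected, then $P$ minus a constant would be an $r$-th power. This is impossible, since every finite value of $P$ has a simple preimage.

So $R$ is reduced. For $(f,g)=(P,Q)$, any expression as in Theorem A therefore has $w,f_1,g_1$ linear. The eight polynomials $P$ have distinct degrees, are decomposable, and are not Chebyshev polynomials. So none of these cases falls under another entry of the list. This completes the proof of Theorem A. ∎
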